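\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[round]{natbib}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PC}{\mathcal{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm{d}}

\title{The Rate of Empirical Optimal Transport\\ for Arbitrary Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

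\begin{document}
\maketitle

\begin{abstract}
\noindent
The rate at which an optimal transport cost can be estimated from $n$ samples is known for particular families of ground costs. We determine it for every bounded lower semi-continuous cost on Polish spaces. The worst-case error of the empirical cost is governed by a sequence of \emph{margin numbers}, which record how strictly a matching of $k$ pairs of points can be optimal. The description is exact up to one logarithm in general, and up to constants for polynomial rates slower than $n^{-1/2}$. For no cost can another estimator gain a power of $n$.

As applications, we characterize the hypothesis under which Staudt and Hundrieser transfer such rates to unbounded settings, answer their question on Wasserstein costs in metric spaces, and find the exact exponent of lower complexity adaptation for smooth costs. If one measure lives on a set of integer dimension $s$ in $\RR^d$, the worst-case rate is $n^{-1/\max(D,2)}$ up to logarithms, where $D=\sum_{l=1}^d 2^{-\lceil l/s\rceil}$. The ambient dimension thus enters the exponent, already for Lipschitz surfaces and the quadratic cost.
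\end{abstract}

\section{Introduction}

Let $\X$ and $\Y$ be Polish spaces and let $c\colon\X\times\Y\to[0,\infty)$ be lower semi-continuous. The \emph{optimal transport cost} between probability measures $\mu\in\PC(\X)$ and $\nu\in\PC(\Y)$ is
\[
 T_c(\mu,\nu)=\inf_{\pi}\int c\dif\pi ,
\]
where $\pi$ runs through the couplings of $\mu$ and $\nu$; see \citet{Vil} for the general theory. In statistical applications, the two measures are accessible only through independent i.i.d.\ samples. We write $\hat\mu_n$ and $\hat\nu_n$ for the empirical measures of samples of size $n$, and we study
\[
 R_n=\sup_{\mu,\nu}\EE\,\big|T_c(\hat\mu_n,\hat\nu_n)-T_c(\mu,\nu)\big|
 \qquad\text{and}\qquad
 M_n=\inf_{\hat T}\sup_{\mu,\nu}\EE\,\big|\hat T-T_c(\mu,\nu)\big| .
\]
The first quantity is the worst-case error of the \emph{empirical optimal transport cost}. The second is the minimax risk over all estimators $\hat T$ based on the two samples.

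The available bounds on $R_n$ combine regularity of the cost with the dimension of one of the spaces. For example, if $\X$ has dimension $s>4$, Lipschitz costs admit the rate $n^{-1/s}$. Smooth costs admit $n^{-2/s}$, provided that $\X$ is a smooth manifold \citep{HSM}. \citet{SH} showed that bounds of this type extend to unbounded costs under nearly optimal moment conditions, taking the rate on bounded sets as a hypothesis. All of these are sufficient conditions, and matching lower bounds are known only for special costs. Two questions remain. Which property of a cost determines its rate? And is there a cost for which the empirical estimator is substantially worse than the best one?

We answer both by means of a quantitative form of cyclical monotonicity.

\begin{definition}[margin numbers]
Pairs $(x_1,y_1),\dots,(x_k,y_k)\in\X\times\Y$ have \emph{margin} $\eps\ge0$ if there are $h_1,\dots,h_k\in\RR$ with
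\begin{equation}\label{eq:margin}
 c(x_i,y_j)-c(x_j,y_j)\ \ge\ h_i-h_j+\eps\qquad\text{for all } i\ne j .
\end{equation}
For bounded $c$ and $k\ge2$, the \emph{margin number} $\sigma_k$ is the supremum of the margins of $k$ pairs. We also set $\sigma_1=\sup c-\inf c$.
\end{definition}

By the negative cycle criterion for difference constraints, \eqref{eq:margin} is solvable exactly when every cyclic exchange of partners among $l\ge2$ of the pairs raises the total cost by at least $l\eps$. In particular,
\begin{equation}\label{eq:swap}
 c(x_i,y_j)+c(x_j,y_i)-c(x_i,y_i)-c(x_j,y_j)\ge2\eps\qquad\text{for } i\neq j .
\end{equation}
It follows that $\sigma_1\ge\sigma_2\ge\dots$, and that the margin numbers do not change when the roles of $\X$ and $\Y$ are swapped. The margin of given pairs is unaffected if a function of $x$ alone or of $y$ alone is added to $c$.

\begin{theorem}[rates for arbitrary costs]\label{thm:main}
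Let $\X$ and $\Y$ be Polish and let $c$ be bounded and lower semi-continuous. The following statements hold for all $n\in\NN$.
\begin{enumerate}[label=(\alph*)]
\item With universal constants,
\begin{equation}\label{eq:main}
 \frac1{\sqrt n}\,\max_{k\le n}\sqrt k\,\sigma_k\ \lesssim\ R_n\ \lesssim\ \frac1{\sqrt n}\sum_{k=1}^n\frac{\sigma_k}{\sqrt k}.
\end{equation}
\item For every $\gamma>0$, we have $M_n\le R_n\le C_\gamma\,n^{\gamma}M_n$, where $C_\gamma$ depends on $\gamma$ alone.
\item If $\sigma_k\asymp k^{-\alpha}$ for some $0\le\alpha<1/2$, then $R_n\asymp n^{-\alpha}$ and $M_n\gtrsim(n\log(en))^{-\alpha}$.
\end{enumerate}
\end{theorem}

No metric, smoothness or dimension is involved in this statement. We add some comments.

\begin{enumerate}[leftmargin=2em,label={\arabic*)}]
\item The two sides of \eqref{eq:main} differ by a factor of at most $\log(en)$. For $0<\alpha<1/2$, no logarithm is lost in the equivalence
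\[
 R_n=O(n^{-\alpha})\quad\Longleftrightarrow\quad\sigma_k=O(k^{-\alpha}).
\]
\item The empirical cost is uniformly consistent if and only if $\sigma_k\to0$. Otherwise, by part (c) with $\alpha=0$, no estimator is.
\item If $c$ is a metric on $\X=\Y$, then $\sigma_k$ for $k\ge2$ is the largest possible separation of $k$ points, by \eqref{eq:swap} and the choice $x_i=y_i$. For general costs, $\sigma_k$ is at most the largest separation of $k$ points of $\X$ in the pseudometric $\sup_y|c(x,y)-c(x',y)|$, and likewise for $\Y$. This recovers the principle that the simpler space controls the rate.
\item Margin numbers cannot determine the logarithmic factors at the critical exponent $1/2$. Both the Euclidean distance on $[0,1]^2$ and the ultrametric $2^{-\min\{l\,:\,x_l\ne y_l\}}$ on $\{1,\dots,4\}^\NN$ have $\sigma_k\asymp k^{-1/2}$. In the first case $R_n\asymp\sqrt{\log(en)/n}$ \citep{AKT,Tal}. In the second, each level of the tree up to $\log_4n$ contributes $n^{-1/2}$ under the uniform measure, and the upper bound in \eqref{eq:main} is attained.
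\end{enumerate}

Theorem~\ref{thm:main} reduces the search for rates to a deterministic packing problem, which we solve in several settings. The main one concerns smooth costs, such as $\|x-y\|^p$ with $p\ge2$. Suppose that $\mu$ is supported on an $s$-dimensional subset of the unit ball of $\RR^d$, while $\nu$ is any measure on that ball. The results for manifolds suggest the rate $n^{-2/s}$, or $n^{-1/2}$ if $s<4$. We show in Theorem~\ref{thm:intrinsic} that, for integer $s$ and up to logarithms, the worst-case rate is instead
\begin{equation}\label{eq:D}
 n^{-1/\max(D,2)}\qquad\text{with}\qquad D=\sum_{l=1}^d2^{-\lceil l/s\rceil}.
\end{equation}
The first $s$ ambient directions contribute $1/2$ each, the next $s$ contribute $1/4$ each, and so on. For instance, the quadratic cost is estimated at the parametric rate if $\mu$ lives on a smooth three-dimensional surface in $\RR^6$. Over Lipschitz surfaces of the same dimension, the rate is $n^{-4/9}$, and no estimator has a better exponent.

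Section~\ref{sec:related} reviews earlier work and Section~\ref{sec:app} contains the applications. The lower bounds are proved in Section~\ref{sec:lower}, and the proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:proof}. Section~\ref{sec:disc} describes what remains open.

\section{Related work}\label{sec:related}

\begin{table}[t]
\centering\small
\begin{tabular}{lcc}
\toprule
Setting & Earlier upper bound & Worst-case rate\\
\midrule
Arbitrary bounded cost & entropy of dual potentials & \eqref{eq:main}\\
Power $p>1$ of a metric, dimension $t$ & $n^{-1/t}$ & $n^{-1/t}$\\
$\|x-y\|_1^p$ on $[0,1]^d$, $p\ge2$ & $n^{-1/d}$ & $n^{-2/(2d-1)}$\\
Smooth cost, $s$-dimensional set in $\RR^d$ & $n^{-1/\min(s,d/2)}$ & $n^{-1/D}$\\
\bottomrule
\end{tabular}
\caption{Bounds that follow from \citet{HSM}, and the sharp rates found here. Logarithms are omitted, and the dimensions are assumed large enough to exclude the parametric rate.}\label{tab}
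\end{table}

For $\mu=\nu$ and powers of a metric, rates in terms of covering numbers go back to \citet{Dud}. They were extended by \citet{BG}, \citet{FG} and \citet{WB}. For Euclidean matching problems, exact constants and fluctuations have recently become accessible \citep{AGGT,FM,HW}.

For $\mu\ne\nu$, \citet{Chi} obtained the rate $n^{-2/d}$ for the quadratic cost in dimension $d>4$ from the entropy of convex functions \citep{Bro}. \citet{MNW} treated H\"older smooth convex costs of the form $h(x-y)$, and \citet{KW} studied the dependence on the separation of the measures. The closest predecessor of our work is \citet{HSM}. They bound the error for general costs by the uniform metric entropy of the dual potentials on either space, and they named the resulting phenomenon \emph{lower complexity adaptation}. Table~\ref{tab} compares their bounds with ours. The decomposition method of \citet{SH} carries such bounds over to unbounded costs.

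Minimax lower bounds for the transport cost were proved by \citet{Lia} and \citet{NWR} for Wasserstein distances, and by \citet{MNW} for smooth costs. The last two papers obtain the effective sample size $n\log n$, which Theorem~\ref{thm:main}(c) extends to general costs. Like these papers, we compare the transport cost with a total variation distance, which is hard to estimate \citep{JHW}. The underlying technique of matching moments is due to \citet{LNS}; see also \citet{CL} and \citet{WY}.

Two further ingredients come from other areas. First, matrices whose assignment problem has a unique solution are called strongly regular in max-plus algebra \citep{BH}. The size of the largest such submatrix is the tropical rank, which describes the dimension of a tropical polytope \citep{DSS}, and \citet{Ser} relates cycle means to the radii of inscribed balls. Margin numbers are a scale-sensitive version of this rank. They control the fat-shattering dimension \citep{ABCH} of the dual potentials, which lets us apply a theorem of \citet{RV}. Second, the proof of \eqref{eq:D} combines the parametrization of monotone sets by \citet{Min} with a packing of convex bodies together with their polars. The latter idea has been used for polytope approximation by \citet{AFM}.

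\section{Applications of the main theorem}\label{sec:app}

In this section, implicit constants may depend on the fixed parameters of each statement, but not on $n$, $k$ or $\eps$. By Theorem~\ref{thm:main}(b), each lower bound on $R_n$ also holds for $M_n$ up to a factor $n^{-\gamma}$, for arbitrary $\gamma>0$.

\subsection{Wasserstein costs on metric spaces}

A metric space $\X$ satisfies $\mathrm{DIM}(t)$ with constant $A$ if every $U\subset\X$ can be covered by $1+A(\operatorname{diam}(U)/r)^t$ balls of radius $r$, for all $r>0$. Under this condition, the $p$-th power of the metric admits the rate $n^{-p/t}$ when $\mu=\nu$ and $t>2p$. \citet[Section~3.2]{SH} ask whether a similar bound holds for $\mu\ne\nu$ and $p>1$. In $\RR^t$, the exponent is $\min(p,2)/t$ for large $t$. In general, however, nothing is gained over $p=1$.

\begin{corollary}[metric spaces]\label{cor:metric}
Let $t>2$, $p\ge1$ and $c=\varrho^p$, where $(\Y,\varrho)$ is a Polish metric space of diameter at most one. If $\X\subset\Y$ is closed and satisfies $\mathrm{DIM}(t)$, then $R_n\lesssim n^{-1/t}$. Conversely, for each $n$ there is a finite subset $\X=\Y$ of a Euclidean space that satisfies these assumptions, with $A$ depending only on $t$, and for which $R_n\gtrsim n^{-1/t}$.
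\end{corollary}

\begin{proof}
The cost is $p$-Lipschitz in $x$. By \eqref{eq:swap}, pairs with margin $\eps$ satisfy $\varrho(x_i,x_j)\ge\eps/p$. Hence $\sigma_k\lesssim k^{-1/t}$, and \eqref{eq:main} gives the upper bound.

For the converse, set $q=2^{-1/t}$ and $\theta=(1-q)/2$. For $\omega\in\{0,1\}^m$, define
\begin{gather*}
 u(\omega)=\theta\,(q^{l}\omega_l)_{l\le m},\qquad v(\omega)=\theta\,(q^{m+1-l}\omega_l)_{l\le m},\\
 x(\omega)=\tfrac12\big(u,\sqrt{1-\|u\|^2},0\big),\qquad y(\omega)=\tfrac12\big(v,0,\sqrt{1-\|v\|^2}\big).
\end{gather*}
Let $\X=\Y\subset\RR^{m+2}$ consist of all points $x(\omega)$ and $y(\omega)$. Since $\|u\|,\|v\|\le1/2$, each of the two families is bi-Lipschitz equivalent to $\{0,1\}^m$ with the ultrametric $q^{\min\{l\,:\,\omega_l\neq\omega'_l\}}$, with constants depending only on $t$. For the second family, the digits are read backwards. Thus $\mathrm{DIM}(t)$ holds uniformly in $m$.

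With $\tau=\theta^2q^{m+1}$, we have $c(x(\omega),y(\omega'))=2^{-p/2}(1-\tau\,\omega\cdot\omega')^{p/2}$. Up to functions of $\omega$ alone or of $\omega'$ alone, this equals
\[
 2^{-p/2-2}\,p\,\tau\,\|\omega-\omega'\|^2+O(\tau^2m^2).
\]
For $m\ge m_0(p,t)$, the $2^m$ pairs $(x(\omega),y(\omega))$ therefore have a margin of order $\tau\asymp2^{-m/t}$. Taking the least such $m$ with $2^m\ge n$ gives $R_n\gtrsim\sigma_n\gtrsim n^{-1/t}$.
\end{proof}

The Euclidean exponent already fails for the Manhattan norm, where an intermediate rate appears.

\begin{corollary}[Manhattan costs]
Let $\X=\Y=[0,1]^d$ and $c(x,y)=\|x-y\|_1^p$ with $p\ge2$ and $d\ge3$. Then $R_n\asymp n^{-2/(2d-1)}$.
\end{corollary}

\begin{proof}
It suffices to show $\sigma_k\asymp k^{-2/(2d-1)}$. For $0<\eps\le1$, let $x_i$ run through the points of $\sqrt\eps\,\mathbb Z\times(\eps\mathbb Z)^{d-1}$ in $[0,1/4]^d$, and put $y_i=x_i+e_1/2$. Let $t$ be the first coordinate of $x_j-x_i$ and $u$ the $\ell^1$-norm of its other coordinates. Then, for some $\kappa_p>0$,
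\[
 c(x_i,y_j)=(1/2+t+u)^p\ge2^{-p}+p2^{1-p}t+\kappa_p(t^2+u).
\]
The term linear in $t$ has the form $h_i-h_j$. This gives $\gtrsim\eps^{-(d-1/2)}$ pairs with margin $\kappa_p\eps$.

Conversely, consider pairs with margin $0<\eps\le1$. Group them according to an index $l$ at which $z_j=x_j-y_j$ has an entry of largest modulus, and according to the cell of a grid of mesh $\eps/C'$ that contains the other $d-1$ coordinates of $x_j$. There are $O(\eps^{-(d-1)})$ groups. For $|t|\le1$,
\[
 \|z_j+te_l\|_1^p\le\|z_j\|_1^p+q_jt+Ct^2,\qquad q_j=p\|z_j\|_1^{p-1}\operatorname{sign}(z_{j,l}).
\]
This is Taylor's theorem if $|t|\le|z_{j,l}|$, and otherwise all terms are $O(t^2)$. Write $t_j=x_{j,l}$. If $C'$ is large, any two pairs in one group satisfy
\[
 c(x_i,y_j)\le c(x_j,y_j)+q_j(t_i-t_j)+C(t_i-t_j)^2+\eps/2 .
\]
With $u_j=2Ct_j-q_j$, inequality \eqref{eq:swap} yields $(t_i-t_j)(u_i-u_j)\ge\eps$. The bounded numbers $t_j+u_j$ are thus $2\sqrt\eps$-separated, and each group has $O(\eps^{-1/2})$ members.
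\end{proof}

\subsection{Smooth costs and intrinsic dimension}

Let $\B$ be the closed unit ball of $\RR^d$ and let $\Y$ be Polish. We consider continuous costs $c\colon\B\times\Y\to[0,\Lambda]$ such that, for all $y\in\Y$,
\begin{equation}\label{eq:SC}
 c(\cdot,y)\ \text{is $\Lambda$-Lipschitz}\qquad\text{and}\qquad c(\cdot,y)-\Lambda\|\cdot\|^2\ \text{is concave}.
\end{equation}
This includes $\|x-y\|^p$ on $\B\times\B$ for $p\ge2$. We restrict the first argument to a closed set $\X\subset\B$ whose covering numbers satisfy
\begin{equation}\label{eq:cover}
 \mathcal N(r,\X)\le A\,r^{-s}\qquad\text{for } 0<r\le1,
\end{equation}
where $0<s\le d$ need not be an integer. For $m\in[0,1]^d$, define
\[
 G_m(v)=\sum_{l=1}^d\big|[m_l,2m_l]\cap[0,v]\big|,\qquad
 \Theta(m)=\min_{0\le v\le1}\big\{s(1-v)+G_m(v)\big\},\qquad
 D=\max_m\Theta(m),
\]
where $|\cdot|$ denotes length. Lemma~\ref{lem:exponent} shows that $D$ is given by \eqref{eq:D} for integer $s$, and that in general
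\begin{equation}\label{eq:Dbounds}
 \frac{sd}{s+d}\le D\le s\,(1-2^{-d/s}).
\end{equation}
In particular, $s/2<D<\min(s,d/2)$ whenever $s<d$.

\begin{theorem}[sharp lower complexity adaptation]\label{thm:intrinsic}
Let $c$ be as above and $0<s\le d$.
\begin{enumerate}[label=(\alph*)]
\item If $\X$ satisfies \eqref{eq:cover}, then $\sigma_k\lesssim(\log^d(ek)/k)^{1/D}$. Hence $R_n\lesssim n^{-1/2}$ if $D<2$, and
\[
 R_n\lesssim n^{-1/D}\log^{d/D}(en)\qquad\text{if } D>2 ,
\]
with one more logarithm if $D=2$. The constants depend only on $d,s,A,\Lambda$. The factors $\log^{d/D}$ can be omitted if $s$ is an integer that divides $d$.
\item Suppose that $\Y\subset\RR^d$ and that $c$ is $C^2$ near an interior point of $\B\times\Y$ at which $\nabla_x\nabla_yc$ is invertible. Then, for each $n\ge2$, there is a finite set $\X$ that satisfies \eqref{eq:cover} with $A=A(d)$ and for which $R_n\gtrsim n^{-1/D}$. If $s$ is an integer, $\X$ lies on the graph of a Lipschitz function over an $s$-dimensional subspace, with Lipschitz constant depending only on $d$.
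\end{enumerate}
\end{theorem}

For part (a), we attach to each pair a shape, described by $d$ lengths, and bound how many pairs of a given shape fit into a small ball. It is essential that one shape serves for all radii.

\begin{lemma}[local count]\label{lem:count}
Let $0<\eps\le1/2$. Suppose that $x_i,u_i\in\B$ and $H_i\in\RR$, $1\le i\le k$, satisfy
\begin{equation}\label{eq:convex}
 H_i\ge H_j+u_j\cdot(x_i-x_j)+\eps\qquad\text{for } i\ne j .
\end{equation}
Then there are numbers $b_{i,l}\in[\eps,1]$ such that, for every $r>0$ and every ball $B$ of radius $r$,
\begin{equation}\label{eq:count}
 \sum_{i\,:\,x_i\in B}\ \prod_{l=1}^d\max\Big\{b_{i,l},\ \min\Big(1,\frac{\eps}{r\,b_{i,l}}\Big)\Big\}\le C_d .
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell_j(x)=H_j+u_j\cdot(x-x_j)$ and $\varphi(x)=\max_j\ell_j(x)+(\|x\|-1)_+$. This function is convex and $2$-Lipschitz on $\RR^d$. With its Legendre transform $\varphi^*$, set
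\[
 \Gamma(x,u)=\varphi(x)+\varphi^*(u)-x\cdot u\ \ge0 .
\]
By \eqref{eq:convex}, we have $\Gamma(x_i,u_i)=0$ and $\Gamma(x_i,u_j)\ge\eps$ for $i\ne j$. The first of these facts gives
\begin{equation}\label{eq:identity}
 \Gamma(x,u)=\Gamma(x,u_i)+\Gamma(x_i,u)-(x-x_i)\cdot(u-u_i).
\end{equation}
The convex functions $z\mapsto\Gamma(x_i+z,u_i)$ and $w\mapsto\Gamma(x_i,u_i+w)$ vanish at the origin and are Legendre transforms of each other.

\emph{Step 1: a box around each pair.} Put $\delta=\eps/12$ and
\[
 V_i=\{w:\Gamma(x_i,u_i+w)\le\delta\},\qquad S_i=\delta\,(V_i-V_i)^\circ ,
\]
where $\circ$ denotes the polar. The set $V_i$ is closed and convex. It lies in $3\B$, because $\varphi^*$ is infinite outside $2\B$. It contains $(\delta/2)\B$, because for $\|w\|\le1$,
\[
 \Gamma(x_i,u_i+w)\le\sup_x\big\{w\cdot(x-x_i)-(\|x\|-1)_+\big\}\le2\|w\| .
\]
Let $z\in S_i$, so that $|z\cdot w|\le\delta$ on $V_i$. If $\Gamma(x_i,u_i+w)=g\in(\delta,\infty)$, then $(\delta/g)w\in V_i$ by convexity, and so $z\cdot w\le g$. Taking the Legendre transform, we conclude that
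\begin{equation}\label{eq:section}
 \Gamma(x_i+z,u_i)\le\delta\qquad\text{for } z\in S_i .
\end{equation}
Define $P_i=x_i+S_i/2$ and $Q_i=u_i+V_i/2$. By convexity and \eqref{eq:identity}, $\Gamma\le5\delta/4$ on $P_i\times Q_i$.

\emph{Step 2: different boxes are strictly monotone.} Let $x=x_i+z/2\in P_i$ and $u\in Q_j$ with $j\ne i$. From $\Gamma(x_i+z,u)\ge0$, \eqref{eq:identity} and \eqref{eq:section}, we get $z\cdot(u-u_i)\le\delta+\Gamma(x_i,u)$. Using \eqref{eq:identity} again,
\[
 \Gamma(x,u)\ge\Gamma(x_i,u)-\tfrac12z\cdot(u-u_i)\ge\tfrac12\big(\Gamma(x_i,u)-\delta\big).
\]
The same argument in the second variable, based at the pair $j$, gives $\Gamma(x_i,u)\ge\frac12(\Gamma(x_i,u_j)-\delta)$. Hence $\Gamma\ge(\eps-3\delta)/4=9\delta/4$ on $P_i\times Q_j$. For $(x,u)\in P_i\times Q_i$ and $(x',u')\in P_j\times Q_j$, it follows that
\[
 (x-x')\cdot(u-u')=\Gamma(x,u')+\Gamma(x',u)-\Gamma(x,u)-\Gamma(x',u')>0 .
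\]
In particular, $x/r+u\ne x'/r+u'$ for every $r>0$.

\emph{Step 3: volumes.} Let $U_i=\big((2r)^{-1}S_i\cap\B\big)+V_i/2$. By Step 2, the sets $x_i/r+u_i+U_i$ are disjoint. Those with $x_i\in B$ lie in a common ball of radius $5$. It therefore suffices to bound $\operatorname{vol}(U_i)$ from below by a multiple of the product in \eqref{eq:count}.

By John's theorem, there is a centered ellipsoid $E_i$ with $E_i\subset V_i-V_i\subset\sqrt d\,E_i$. Its semi-axes $b_{i,1},\dots,b_{i,d}$ lie in $[\delta/\sqrt d,6]$ and do not depend on $r$. Moreover, $S_i\supset(\delta/\sqrt d)E_i^\circ$. The symmetric convex set $U_i-U_i$ contains both $E_i/2$ and $(2r)^{-1}S_i\cap\B$. Along the $l$-th axis of $E_i$, it thus contains a centered segment whose length is at least a constant times the $l$-th factor in \eqref{eq:count}. The convex hull of these orthogonal segments has volume at least a constant times the product. The Rogers--Shephard inequality $\operatorname{vol}(U_i-U_i)\le\binom{2d}{d}\operatorname{vol}(U_i)$ now gives the claim; see \citet{Sch} for both classical results. Finally, truncating the $b_{i,l}$ to $[\eps,1]$ only changes $C_d$.
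\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intrinsic}]
(a) Consider $k\ge2$ pairs with margin $\eps'\in(0,\Lambda]$. Choose $J\in\NN$ such that $\eps=2^{-J}$ lies in $(\eps'/(6\Lambda),\eps'/(3\Lambda)]$. By \eqref{eq:SC}, the function $(\Lambda\|\cdot\|^2-c(\cdot,y_j))/(3\Lambda)$ is convex and $1$-Lipschitz on $\B$, so it has a subgradient $u_j\in\B$ at $x_j$. Then \eqref{eq:margin} implies \eqref{eq:convex} with $H_i=(\Lambda\|x_i\|^2-h_i)/(3\Lambda)$.

Assign to each index $i$ a type $a\in\{0,\dots,J\}^d$ such that $b_{i,l}$ is within a factor $2$ of $2^{-a_l}$ for all $l$. For $m=a/J$ and $r=\eps^{1-v}$ with $v\in[0,1]$, the product in \eqref{eq:count} is of order
\[
 \prod_l\eps^{\min(m_l,(v-m_l)_+)}=\eps^{G_m(v)} .
\]
Covering $\X$ by $Ar^{-s}$ balls of radius $r$, we see that there are $\lesssim\eps^{-s(1-v)-G_m(v)}$ indices of type $a$. We choose the best $v$ for each type and obtain
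\begin{equation}\label{eq:types}
 k\lesssim\sum_{a\in\{0,\dots,J\}^d}2^{J\,\Theta(a/J)}\le(J+1)^d\,\eps^{-D}.
\end{equation}
If $\eps\ge k^{-1/D}$, then $J\lesssim\log(ek)$, so in all cases $\eps\lesssim(\log^d(ek)/k)^{1/D}$. If $s$ is an integer that divides $d$, Lemma~\ref{lem:exponent} shows that the terms in \eqref{eq:types} decay geometrically with the distance from finitely many points. The sum is then $O(\eps^{-D})$. The bounds on $R_n$ follow from \eqref{eq:main}.

(b) Let $m$ maximize $\Theta$. We may assume $m_l\le1/2$, since replacing a larger entry by $1/2$ does not decrease $G_m$ on $[0,1]$. As $G_m(1)\ge D$, there is $v_*\le1$ with $G_m(v_*)=D$. Put $m_l'=|[m_l,2m_l]\cap[0,v_*]|$, so that $m_l'\le m_l$ and $\sum_lm'_l=D$. For integer $s$, we take $m_l=m'_l=2^{-\lceil l/s\rceil}$ and $v_*=1$. Given $\eps\in(0,1)$, define
\[
 I=\big\{i\in\mathbb Z^d:0\le i_l\le\eps^{-m'_l}/(2d)\big\},\qquad
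 \xi(i)=\big(\eps^{1-m_l}\,i_l\big)_{l\le d}\in\B .
\]
The grid $\Xi_\eps=\xi(I)$ has at least $(2d)^{-d}\eps^{-D}$ points.

\emph{Dimension of the grid.} Let $r=\eps^{1-v}$ with $v\in[0,1]$. The values of the $l$-th coordinate are covered by $\lesssim\eps^{-|[m_l,m_l+m_l']\cap[v,1]|}$ intervals of length $r$. These exponents add up to $(D-G_m(v))_+\le s(1-v)$, so $\mathcal N(r,\Xi_\eps)\lesssim r^{-s}$. For $r<\eps$, the same holds because $|I|\lesssim\eps^{-D}\le r^{-s}$.

For integer $s$, let $\Pi\colon\RR^d\to\RR^s$ add up the coordinates within each residue class modulo $s$. Suppose that $l$ is the first index in some class at which $i,j\in I$ differ. Each later index $l'$ in that class has $2m_{l'}\le m_l$, so its coordinate varies by at most $\eps^{1-m_l}/(2d)$. The later coordinates together thus differ by at most $|\xi_l(i)-\xi_l(j)|/2$. This shows $\|\xi(i)-\xi(j)\|\le3\|\Pi\xi(i)-\Pi\xi(j)\|$. By Lipschitz extension, $\Xi_\eps$ lies on a Lipschitz graph over $(\ker\Pi)^\perp$.

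\emph{Margin of the grid.} Let $(x_0,y_0)$ be the given interior point and $u_0=\nabla_xc(x_0,y_0)$. Fix a product of balls around $(x_0,y_0)$ on which $c$ is $C^2$ with $\|\nabla_x^2c\|\le\Lambda'$. By the inverse function theorem, there is $\eta\in(0,1]$ such that $\nabla_xc(x,y)=u$ has a solution with $(x,y)$ in this neighborhood whenever $\|x-x_0\|\le\eta$ and $\|u-u_0\|\le\eta$. For $0<\theta\le\eta/(1+\Lambda')$, set $x_i=x_0+\theta\xi(i)$ and
\[
 f(x_0+z)=u_0\cdot z-\frac{\Lambda'}2\|z\|^2-\frac12\sum_{l=1}^d\eps^{2m_l-1}z_l^2 .
\]
Since $\eps^{m_l}i_l\le1/(2d)$, we have $\|\nabla f(x_j)-u_0\|\le\eta$. We can therefore choose $y_j$ with $\nabla_xc(x_j,y_j)=\nabla f(x_j)$. The function $c(\cdot,y_j)-f$ has a critical point at $x_j$, and its Hessian is at least $\operatorname{diag}(\eps^{2m_l-1})$. Hence
\[
 c(x_i,y_j)-c(x_j,y_j)\ge f(x_i)-f(x_j)+\tfrac12\theta^2\eps\,\|i-j\|^2 ,
\]
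so these pairs have margin $\theta^2\eps/2$. With $\eps=((2d)^dn)^{-1/D}$ and $\X=x_0+\theta\,\Xi_\eps$, we obtain $R_n\gtrsim\sigma_n\gtrsim n^{-1/D}$.
\end{proof}

\begin{remark}[a single set]
The compact set $\X=x_0+\bigcup_{j\ge1}\theta j^{-2/s}\,\Xi_{2^{-j}}$ attains the exponent for all $n$ simultaneously. The copies with $\theta j^{-2/s}\le r$ lie in one ball of radius $r$, and the others are covered by $\lesssim r^{-s}\sum_jj^{-2}$ such balls. Thus \eqref{eq:cover} holds, while the proof above gives $\sigma_k\gtrsim k^{-1/D}\log^{-4/s}(ek)$.
\end{remark}

\subsection{Unbounded costs}

Let $c$ be lower sem-continuous with $c(x,y)\le c_\X(x)+c_\Y(y)$, where $c_\X,c_\Y\ge0$ are lower semi-continuous as well. The hypothesis $\mathrm{BC}(\kappa,\alpha)$ of \citet{SH} requires
\[
 \EE\,\big|T_c(\hat\mu_n,\hat\nu_m)-T_c(\mu,\nu)\big|\le\kappa\,r\min(n,m)^{-\alpha}
\]
for all $n,m\in\NN$, all $r\ge1$, and all $\mu$ and $\nu$ concentrated on $\{c_\X\le r\}$ and $\{c_\Y\le r\}$. Their Theorem~1.1 states that it implies
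\begin{equation}\label{eq:unbounded}
 \EE\,\big|T_c(\hat\mu_n,\hat\nu_n)-T_c(\mu,\nu)\big|\lesssim n^{-\alpha}+n^{-(q-1)/q}
\end{equation}
whenever $1<q\le2$ and $c_\X$ and $c_\Y$ have finite moments of some order larger than $q$ under $\mu$ and $\nu$. Let $\sigma_k(r)$ denote the margin numbers of $c$ on $\{c_\X\le r\}\times\{c_\Y\le r\}$, taken to be zero if this set is empty.

\begin{corollary}[bounded convergence hypothesis]
Let $0<\alpha<1/2$. Then $\mathrm{BC}(\kappa,\alpha)$ holds for some $\kappa$ if and only if $\sigma_k(r)\lesssim r\,k^{-\alpha}$ uniformly in $r\ge1$ and $k\in\NN$.
\end{corollary}

\begin{proof}
The sublevel sets are closed, and $c\le2r$ on their product. Necessity follows from $\sigma_n\lesssim R_n$. Sufficiency follows from the bound \eqref{eq:unequal} for unequal sample sizes.
\end{proof}

For example, let $\X\subset\Y=\RR^d$ be closed and satisfy $\mathrm{DIM}(s)$. Take $c(x,y)=\|x-y\|^p$ with $p\ge2$ and $c_\X=c_\Y=2^p\|\cdot\|^p$. Rescaling the sublevel sets into $\B$ and applying Theorem~\ref{thm:intrinsic} yields \eqref{eq:unbounded} for every $0<\alpha<1/\max(D,2)$. For Lipschitz surfaces of dimension $s>2$, this improves on the exponent $1/s$ of \citet{SH}.

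\section{Lower bounds}\label{sec:lower}

From here on, $c$ is as in Theorem~\ref{thm:main}, and constants are universal unless stated otherwise.

\subsection{Parametric lower bound}

After possibly swapping $\X$ and $\Y$, there are points $x,x',y$ with $|c(x,y)-c(x',y)|\ge\sigma_1/3$. Let $\nu=\delta_y$ and $\mu_\pm=(\frac12\pm\eta)\delta_x+(\frac12\mp\eta)\delta_{x'}$ with $\eta=1/(8\sqrt n)$. The two transport costs differ by at least $2\eta\sigma_1/3$. By Pinsker's inequality, the laws of the samples are within total variation distance $1/2$. Le Cam's two-point argument gives
\begin{equation}\label{eq:parametric}
 R_n\ge M_n\gtrsim\sigma_1/\sqrt n .
\end{equation}

\subsection{Lower bound for the empirical cost}

Fix $k\ge2$ pairs with margin $\eps>0$. By \eqref{eq:swap}, the points $x_i$ are distinct, and so are the $y_i$. With $g_j=c(x_j,y_j)-h_j$, the matrix $c(x_i,y_j)-h_i-g_j$ vanishes on the diagonal and is at least $\eps$ elsewhere. Consequently, the vectors $h$ and $g$ have oscillation at most $\sigma_1$. Moreover, for probability vectors $a$ and $b$, the measures $\mu_a=\sum_ia_i\delta_{x_i}$ and $\nu_b=\sum_ib_i\delta_{y_i}$ satisfy
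\begin{equation}\label{eq:tv}
 T_c(\mu_a,\nu_b)\ge h\cdot a+g\cdot b+\frac\eps2\|a-b\|_1,\qquad\text{with equality if } a=b .
\end{equation}

Let $k\le n$, let $a=b$ be uniform, and let $\hat a$ and $\hat b$ be the empirical frequencies. The linear terms in \eqref{eq:tv} are unbiased, so Jensen's inequality gives
\[
 R_n\ge\frac\eps2\,\EE\|\hat a-\hat b\|_1\ge\frac\eps2\,\EE\|\hat a-a\|_1=\frac{\eps k}{2n}\,\EE|S| ,
\]
where $S$ is a centered $\mathrm{Bin}(n,1/k)$ variable. Its variance $v$ satisfies $v\ge n/(2k)\ge1/2$, and $\EE S^4\le3v^2+v\le5v^2$. By H\"older's inequality, $\EE|S|\ge\sqrt{v/5}$. Together with \eqref{eq:parametric}, this proves
\begin{equation}\label{eq:pluglower}
 R_n\gtrsim\sigma_k\sqrt{k/n}\qquad\text{for } 1\le k\le n .
\end{equation}

\subsection{Lower bound for arbitrary estimators}

Inequality \eqref{eq:tv} provides pairs of measures with a large transport cost. A minimax bound also needs statistically similar pairs with a small cost. The margin gives no upper bound on the off-diagonal costs, so we use the margin numbers of smaller index for this purpose.

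\begin{proposition}[minimax bound]\label{prop:minimax}
Let $0<\gamma<1/2$. Suppose that $N\le n\log(en)$ satisfies
\begin{equation}\label{eq:record}
 k^{1/2-\gamma}\sigma_k\le N^{1/2-\gamma}\sigma_N\qquad\text{for all } k\le N .
\end{equation}
Then $M_n\gtrsim\sigma_N\sqrt{N/(n\log(en))}$, with a constant depending only on $\gamma$.
\end{proposition}

\begin{proof}
We will choose a small universal constant $\kappa$, then a large $K=K(\gamma)\ge2$, and then a large $N_0=N_0(\gamma)$. For $N\le N_0$, the claim follows from \eqref{eq:parametric}. Assume therefore that $N>N_0$ and $\sigma_N>0$, and fix $N$ pairs with margin $\eps=\sigma_N/2$. Put
\[
 L=\lceil2\log_2N\rceil,\qquad\zeta=\frac\kappa K\sqrt{\frac N{n\log(en)}},\qquad\lambda=\frac{8n}N .
\]
Let $P_0$ and $P_1$ be the laws from Lemma~\ref{lem:moments}. Under hypothesis $j\in\{0,1\}$, draw $W_1,\dots,W_N$ independently from $P_j$ and set
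\[
 \tilde a_i=(1+\zeta W_i)^2,\qquad\tilde b_i=(1-\zeta W_i)^2 .
\]
Let $S_a$ and $S_b$ be the sums of these weights, and let $a=\tilde a/S_a$ and $b=\tilde b/S_b$. The unknown measures are $\mu_a$ and $\nu_b$.

\emph{Step 1: reduction to linear expressions in $W$.} Under both hypotheses, the weights have mean $1+\zeta^2\EE W_1^2\in[1,2]$ and variance $O(\zeta^2K^2L)$. Set $\Delta=\zeta K\sqrt{L/N}$, and let $\bar h$ and $\bar g$ be the averages of $h$ and $g$. By Chebyshev's inequality, with probability at least $0.99$, we have $S_a,S_b\in[N/2,3N]$ as well as
\[
 |S_a-S_b|\lesssim N\Delta,\qquad|h\cdot a-\bar h|+|h\cdot b-\bar h|+|g\cdot b-\bar g|\lesssim\sigma_1\Delta .
\]
Call this event $\Omega$. On $\Omega$, we also have $\|a-b-4\zeta W/S_a\|_1=|S_a-S_b|/S_a\lesssim\Delta$.

Let $\F$ be the class \eqref{eq:class} for the points $x_i$ and $y_i$. We bound $T_c(\mu_a,\nu_b)$ from below by \eqref{eq:tv}. For an upper bound, we compare it with $T_c(\mu_b,\nu_b)=(h+g)\cdot b$ by means of \eqref{eq:stability}. With $t_0=\bar h+\bar g$, this gives, on $\Omega$,
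\begin{equation}\label{eq:sandwich}
 \frac{\sigma_N\zeta}{3N}\sum_i|W_i|-C\sigma_1\Delta\ \le\ T_c(\mu_a,\nu_b)-t_0\ \le\ \frac{8\zeta}N\sup_{f\in\F}\Big|\sum_iW_if(x_i)\Big|+C\sigma_1\Delta .
\end{equation}
By \eqref{eq:record} with $k=1$, the error term satisfies $C\sigma_1\Delta\le CK\sqrt L\,N^{-\gamma}\sigma_N\zeta$. This is at most $\sigma_N\zeta/16$ if $N_0$ is large.

\emph{Step 2: the costs are separated.} Under $P_1$, all $|W_i|$ are at least one. Hence $T_c(\mu_a,\nu_b)\ge t_0+\sigma_N\zeta/4$ on $\Omega$.

Under $P_0$, write $W_i=\xi_i\int_0^\infty1(|W_i|>t)\dif t$, where the $\xi_i$ are uniform signs independent of the moduli. For a set $I$ of $m\le N$ indices, Lemma~\ref{lem:rademacher} and \eqref{eq:record} yield
\[
 \EE\sup_{f\in\F}\Big|\sum_{i\in I}\xi_if(x_i)\Big|\lesssim\sqrt m\,N^{1/2-\gamma}\sigma_N\sum_{k\le m}k^{\gamma-1}\le\frac{N\sigma_N}\gamma\Big(\frac mN\Big)^{1/2+\gamma}.
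\]
We apply this to $I=\{i:|W_i|>t\}$. Jensen's inequality and \eqref{eq:tails} give
\[
 \frac1N\,\EE\sup_{f\in\F}\Big|\sum_iW_if(x_i)\Big|\lesssim\frac{\sigma_N}\gamma\int_0^\infty P_0(|W|>t)^{1/2+\gamma}\dif t\lesssim\frac{\sigma_N}{\gamma K^{2\gamma}} .
\]
If $K$ is large, Markov's inequality and \eqref{eq:sandwich} show that, with probability at least $0.98$, the event $\Omega$ occurs and $T_c(\mu_a,\nu_b)\le t_0+\sigma_N\zeta/8$.

\emph{Step 3: the hypotheses cannot be told apart.} Suppose that we observe conditionally independent Poisson counts with means $\lambda\tilde a_i$ and $\lambda\tilde b_i$. The variables $\zeta W_i$ are bounded by $\tau=2KL\zeta$. Since $L\lesssim\log(en)$, a small choice of $\kappa$ ensures
\[
 16\lambda\tau^2=\frac{512\,\kappa^2L^2}{\log(en)}\le L\log2 .
\]
By Lemma~\ref{lem:poisson} and independence over $i$, the laws of the counts under the two hypotheses are within total variation distance $N2^{-L}\le1/N$.

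Now let $\hat T$ be an estimator with worst-case risk $\rho$. List the points $x_i$ in random order with the observed multiplicities, and likewise the points $y_i$. On $\Omega$, both lists have expected length at least $4n$. As $N>N_0$ forces $n$ to be large, both have length at least $n$ with conditional probability at least $0.99$. In that case, their first $n$ entries are independent i.i.d.\ samples from $\mu_a$ and $\nu_b$. We apply $\hat T$ to them and decide for hypothesis $1$ if $\hat T>t_0+3\sigma_N\zeta/16$. By Step 2, each error probability of this test is at most $0.03+16\rho/(\sigma_N\zeta)$. Their sum is at least $1-1/N$, so $\rho\gtrsim\sigma_N\zeta$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

It remains to show that matchings with a large margin are the only obstruction to fast convergence. The reason is that a dual potential is a minimum of shifted sections $c(\cdot,y)$ of the cost. If a potential is low at one point of a finite set and high at all others, then so is one of these sections, and this singles out a partner for that point.

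\subsection{Shattering and the upper bound}

For finite sets $\X_0\subset\X$ and $\Y_0\subset\Y$, let
\begin{equation}\label{eq:class}
 \F=\Big\{f\colon\X_0\to\RR\ \Big|\ f=\min_{y\in\Y_0}\big(c(\cdot,y)-g(y)\big)\text{ for some }g\colon\Y_0\to\RR,\ \min f=0\Big\}.
\end{equation}
These functions take values in $[0,\sigma_1]$. By linear programming duality, all $\mu,\mu'\in\PC(\X_0)$ and $\nu\in\PC(\Y_0)$ satisfy
\begin{equation}\label{eq:stability}
 |T_c(\mu',\nu)-T_c(\mu,\nu)|\le\sup_{f\in\F}\Big|\int f\dif(\mu'-\mu)\Big| .
\end{equation}

A class $\mathcal G$ of real functions on a finite set \emph{$t$-shatters} the points $x_1,\dots,x_k$ if there are levels $h_1,\dots,h_k$ with the following property: for each $I\subset\{1,\dots,k\}$, some $f\in\mathcal G$ satisfies $f(x_i)\le h_i$ for $i\in I$ and $f(x_i)\ge h_i+t$ for $i\notin I$. Let $v(\mathcal G,t)$ be the largest size of a $t$-shattered set. \citet[Theorem~1.2]{RV} proved that the integrals of the square roots of the uniform $L^2$-entropy and of $v(\mathcal G,\cdot)$ agree up to universal constants. In particular, for every probability measure $P$,
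\begin{equation}\label{eq:RV}
 \int_0^\infty\sqrt{\log\mathcal N(t,\mathcal G,L^2(P))}\dif t\lesssim\int_0^\infty\sqrt{v(\mathcal G,t)}\dif t .
\end{equation}

\begin{lemma}[Rademacher bound]\label{lem:rademacher}
For $x_1,\dots,x_m\in\X_0$ and independent uniform signs $\xi_i$,
\[
 \EE\sup_{f\in\F}\Big|\sum_{i=1}^m\xi_if(x_i)\Big|\lesssim\sqrt m\,\sum_{k=1}^m\frac{\sigma_k}{\sqrt k}.
\]
\end{lemma}

\begin{proof}
We first show that $\sigma_k\ge t$ if $\F$ $t$-shatters $k$ points $z_1,\dots,z_k$. For $k=1$, this follows from $0\le f\le\sigma_1$. For $k\ge2$ and each $j$, choose $f_j\in\F$ with $f_j(z_j)\le h_j$ and $f_j(z_i)\ge h_i+t$ for all $i\ne j$. Let $y_j$ attain the minimum that defines $f_j(z_j)$. Then
\[
 c(z_i,y_j)-c(z_j,y_j)\ge f_j(z_i)-f_j(z_j)\ge h_i-h_j+t\qquad\text{for } i\ne j,
\]
so the pairs $(z_j,y_j)$ have margin $t$.

The restriction $\mathcal G$ of $\F$ to $\{x_1,\dots,x_m\}$ thus satisfies $v(\mathcal G,t)\le\#\{k\le m:\sigma_k\ge t\}$. Since $\sigma_k$ is non-increasing,
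\[
 \int_0^\infty\sqrt{v(\mathcal G,t)}\dif t\le\sum_{k=1}^m\big(\sqrt k-\sqrt{k-1}\big)\sigma_k\le\sum_{k=1}^m\frac{\sigma_k}{\sqrt k}.
\]
The claim follows from Dudley's entropy bound and \eqref{eq:RV} with $P=m^{-1}\sum_i\delta_{x_i}$. The base point of the chaining contributes at most $\sigma_1\sqrt m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) The lower bound is \eqref{eq:pluglower}. Let $U_n$ denote the right-hand side of \eqref{eq:main}. We prove, for all sample sizes $n$ and $m$, that
\begin{equation}\label{eq:unequal}
 \EE\,\big|T_c(\hat\mu_n,\hat\nu_m)-T_c(\mu,\nu)\big|\le C(U_n+U_m).
\end{equation}
Suppose first that $\mu$ and $\nu$ have finite supports $\X_0$ and $\Y_0$. By \eqref{eq:stability}, symmetrization and Lemma~\ref{lem:rademacher}, replacing $\mu$ by $\hat\mu_n$ changes the transport cost by $O(U_n)$ in mean, uniformly in the second measure. The same argument applies to $\nu$, because margin numbers are symmetric in $\X$ and $\Y$. This proves \eqref{eq:unequal} for finite supports.

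For general $\mu$ and $\nu$, an optimal plan $\pi$ exists, and $T_c$ is lower semi-continuous under weak convergence \citep[Theorems~4.1 and~5.10]{Vil}. Draw $N$ independent pairs from $\pi$, and let $\mu'_N$ and $\nu'_N$ be the marginals of their empirical measure $\pi_N$. Almost surely,
\[
 T_c(\mu,\nu)\le\liminf_{N\to\infty}T_c(\mu'_N,\nu'_N)\le\limsup_{N\to\infty}T_c(\mu'_N,\nu'_N)\le\lim_{N\to\infty}\int c\dif\pi_N=T_c(\mu,\nu).
\]
Next, sample $n$ points from $\mu'_N$ and $m$ points from $\nu'_N$ by drawing $n+m$ independent uniform indices from $\{1,\dots,N\}$. These indices are distinct with probability $p_N\to1$. Conditionally on this event, the selected points form independent i.i.d.\ samples from $\mu$ and $\nu$. The finite case therefore gives
\[
 p_N\,\EE\,\big|T_c(\hat\mu_n,\hat\nu_m)-T_c(\mu,\nu)\big|\le C(U_n+U_m)+\EE\,\big|T_c(\mu'_N,\nu'_N)-T_c(\mu,\nu)\big| .
\]
The last term tends to zero by bounded convergence, which proves \eqref{eq:unequal}.

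(b) Let $0<\gamma<1/2$, and let $N$ maximize $k^{1/2-\gamma}\sigma_k$ over $k\le n$. Then \eqref{eq:record} holds, and $\sqrt k\,\sigma_k\le n^\gamma\sqrt N\sigma_N$ for all $k\le n$. Part (a) and Proposition~\ref{prop:minimax} yield
\[
 R_n\lesssim n^\gamma\log(en)\,\sigma_N\sqrt{N/n}\le C_\gamma\,n^\gamma\log^{3/2}(en)\,M_n .
\]
Since $\gamma$ can be taken arbitrarily small, the claim follows.

(c) Here the constants may depend on $\alpha$ and on the constants in the assumption. The statement on $R_n$ follows from (a). Choose $0<\gamma<1/2-\alpha$, and let $N$ maximize $k^{1/2-\gamma}\sigma_k\asymp k^{1/2-\gamma-\alpha}$ over $k\le n\log(en)$. Then $N\asymp n\log(en)$, and Proposition~\ref{prop:minimax} gives $M_n\gtrsim\sigma_N\asymp(n\log(en))^{-\alpha}$.
\end{proof}

\subsection{Auxiliary results}

The following two lemmas were used in Proposition~\ref{prop:minimax}. The first provides two laws with many equal moments, one of which avoids the origin while the other is mostly concentrated there.

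\begin{lemma}[matching moments]\label{lem:moments}
For $K\ge2$ and $L\in\NN$, there are symmetric laws $P_0$ and $P_1$ on $[-2KL,2KL]$ whose moments agree up to order $2L+2$, such that $P_1(|W|\ge1)=1$ and
\begin{equation}\label{eq:tails}
 P_0(|W|>t)\lesssim K^{-2}\min\{1,(K/t)^3\}\qquad\text{for } t>0 .
\end{equation}
Under both laws, $\EE W^2\lesssim1$ and $\EE W^4\lesssim K^2L$.
\end{lemma}

\begin{proof}
Let $Z=\{0,K\}\cup\{2jK:1\le j\le L\}$. By Lagrange interpolation, every polynomial $Q$ of degree at most $L+1$ satisfies
\[
 Q(1)=\sum_{z\in Z}w_zQ(z^2),\qquad w_z=\prod_{z'\in Z\setminus\{z\}}\frac{1-z'^2}{z^2-z'^2}.
\]
Here $w_0>0$. Wallis' product gives $|w_K|\le K^{-2}\prod_{j\ge1}4j^2/(4j^2-1)=\pi/(2K^2)$. For the remaining nodes,
\[
 |w_{2jK}|\le\frac1{4j^2K^2(4j^2-1)}\prod_{\substack{1\le i\le L\\ i\ne j}}\frac{i^2}{|i^2-j^2|}\le\frac1{6j^4K^2},
\]
because the product equals $2(L!)^2/((L-j)!\,(L+j)!)\le2$. Thus $|w_z|\le3K^2/z^4$ for all $z\neq0$.

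The signed measure $\delta_1-\sum_zw_z\delta_z$ annihilates the even polynomials of degree at most $2L+2$. Its positive and negative parts have a common mass, which is at least one. We normalize and symmetrize them to obtain $P_1$ and $P_0$, respectively. The positive part does not charge the origin, so $|W|\ge1$ under $P_1$. Under $P_0$, we have $|W|\in Z$ and $P_0(|W|=z)\le3K^2/z^4$ for $z\ne0$. Summing over $Z\subset K\mathbb Z$ gives \eqref{eq:tails} and the two moment bounds. The latter carry over to $P_1$ since $2L+2\ge4$.
\end{proof}

\begin{lemma}[Poisson mixtures]\label{lem:poisson}
Let $p_z=\mathrm{Poi}(\lambda(1+z)^2)\otimes\mathrm{Poi}(\lambda(1-z)^2)$ with $\lambda>0$. If two laws on $[-\tau,\tau]$ have equal moments up to order $2L$, the corresponding mixtures of $p_z$ are within total variation distance $4^{-L}e^{16\lambda\tau^2}$.
\end{lemma}

\begin{proof}
Each entry of the probability mass function $p_z$ is an entire function of $z$. Since $|w|^2-\operatorname{Re}(w^2)=2(\operatorname{Im}w)^2$, we have $\|p_z\|_{\ell^1}=\exp(4\lambda(\operatorname{Im}z)^2)$ for complex $z$. Cauchy's formula on the circle $|z|=2\tau$ bounds the $\ell^1$-norm of the $j$-th Taylor coefficient at the origin by $(2\tau)^{-j}e^{16\lambda\tau^2}$. On $[-\tau,\tau]$, the Taylor polynomial of degree $2L$ therefore approximates $p_z$ within $4^{-L}e^{16\lambda\tau^2}$ in $\ell^1$. This polynomial has the same integral under both laws.
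\end{proof}

\section{Discussion}\label{sec:disc}

Margin numbers determine the worst-case exponent for estimating a bounded optimal transport cost, and the empirical cost always attains this exponent. The applications show that it can differ from what the smoothness of the cost and the intrinsic dimension suggest.

Three limitations should be noted. First, the comparison of $R_n$ and $M_n$ loses only a logarithm when the margin numbers decay like a power $k^{-\alpha}$ with $\alpha<1/2$, but a factor $n^{o(1)}$ in general. We do not know whether a fixed power of $\log n$ suffices for all costs. Second, Theorem~\ref{thm:intrinsic} restricts only one of the two measures. If both have low-dimensional support, Corollary~\ref{cor:metric} gives the best exponent valid in all ambient dimensions, but we have not determined the exponent for a fixed ambient dimension. Third, all our lower bounds concern the worst case. A particular pair of measures may converge faster than the margin numbers of its supports indicate.

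\begin{thebibliography}{99}\small

\bibitem[Ajtai et~al.(1984)]{AKT} M.~Ajtai, J.~Koml\'os and G.~Tusn\'ady (1984). On optimal matchings. \emph{Combinatorica} 4.

\bibitem[Alon et~al.(1997)]{ABCH} N.~Alon, S.~Ben-David, N.~Cesa-Bianchi and D.~Haussler (1997). Scale-sensitive dimensions, uniform convergence, and learnability. \emph{J. ACM} 44.

\bibitem[Armegioiu et~al.(2026)]{AGGT} V.~Armegioiu, M.~Goldman, F.~Grotto and D.~Trevisan (2026). Exact asymptotics for the 2D Euclidean random matching problem. arXiv:2609.08717.

\bibitem[Arya et~al.(2012)]{AFM} S.~Arya, G.~D.~da~Fonseca and D.~M.~Mount (2012). Polytope approximation and the Mahler volume. \emph{Proc. ACM--SIAM Symposium on Discrete Algorithms}.

\bibitem[Boissard and Le~Gouic(2014)]{BG} E.~Boissard and T.~Le~Gouic (2014). On the mean speed of convergence of empirical and occupation measures in Wasserstein distance. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 50.

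\bibitem[Bronshtein(1976)]{Bro} E.~M.~Bronshtein (1976). $\eps$-entropy of convex sets and functions. \emph{Siberian Math. J.} 17.

\bibitem[Butkovi\v{c} and Hevery(1985)]{BH} P.~Butkovi\v{c} and F.~Hevery (1985). A condition for the strong regularity of matrices in the minimax algebra. \emph{Discrete Appl. Math.} 11.

\bibitem[Cai and Low(2011)]{CL} T.~T.~Cai and M.~G.~Low (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. \emph{Ann. Statist.} 39.

\bibitem[Chizat et~al.(2020)]{Chi} L.~Chizat, P.~Roussillon, F.~L\'eger, F.-X.~Vialard and G.~Peyr\'e (2020). Faster Wasserstein distance estimation with the Sinkhorn divergence. \emph{Adv. Neural Inf. Process. Syst.} 33.

\bibitem[Develin et~al.(2005)]{DSS} M.~Develin, F.~Santos and B.~Sturmfels (2005). On the rank of a tropical matrix. In \emph{Combinatorial and Computational Geometry}, MSRI Publ. 52.

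\bibitem[Dudley(1969)]{Dud} R.~M.~Dudley (1969). The speed of mean Glivenko--Cantelli convergence. \emph{Ann. Math. Statist.} 40.

\bibitem[Feng and Mordant(2026)]{FM} S.~Feng and G.~Mordant (2026). Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597.

\bibitem[Fournier and Guillin(2015)]{FG} N.~Fournier and A.~Guillin (2015). On the rate of convergence in Wasserstein distance of the empirical measure. \emph{Probab. Theory Related Fields} 162.

\bibitem[Huesmann and Wachtel(2026)]{HW} M.~Huesmann and A.~Wachtel (2026). Asymptotic transportation cost of the optimal matching subject to different boundary conditions. arXiv:2611.17066.

\bibitem[Hundrieser et~al.(2024)]{HSM} S.~Hundrieser, T.~Staudt and A.~Munk (2024). Empirical optimal transport between different measures adapts to lower complexity. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 60.

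\bibitem[Jiao et~al.(2018)]{JHW} J.~Jiao, Y.~Han and T.~Weissman (2018). Minimax estimation of the $L_1$ distance. \emph{IEEE Trans. Inform. Theory} 64.

\bibitem[Kato and Wang(2026)]{KW} K.~Kato and B.~Wang (2026). Minimax rates for estimating optimal transport distances with vanishing separation. arXiv:2611.37713.

\bibitem[Lepski et~al.(1999)]{LNS} O.~Lepski, A.~Nemirovski and V.~Spokoiny (1999). On estimation of the $L_r$ norm of a regression function. \emph{Probab. Theory Related Fields} 113.

\bibitem[Liang(2019)]{Lia} T.~Liang (2019). On the minimax optimality of estimating the Wasserstein metric. arXiv:1908.10324.

\bibitem[Manole and Niles-Weed(2024)]{MNW} T.~Manole and J.~Niles-Weed (2024). Sharp convergence rates for empirical optimal transport with smooth costs. \emph{Ann. Appl. Probab.} 34.

\bibitem[Minty(1962)]{Min} G.~J.~Minty (1962). Monotone (nonlinear) operators in Hilbert space. \emph{Duke Math. J.} 29.

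\bibitem[Niles-Weed and Rigollet(2022)]{NWR} J.~Niles-Weed and P.~Rigollet (2022). Estimation of Wasserstein distances in the spiked transport model. \emph{Bernoulli} 28.

\bibitem[Rudelson and Vershynin(2006)]{RV} M.~Rudelson and R.~Vershynin (2006). Combinatorics of random processes and sections of convex bodies. \emph{Ann. of Math.} 164.

\bibitem[Schneider(2014)]{Sch} R.~Schneider (2014). \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed. Cambridge University Press.

\bibitem[Sergeev(2007)]{Ser} S.~Sergeev (2007). Max-plus definite matrix closures and their eigenspaces. \emph{Linear Algebra Appl.} 421.

\bibitem[Staudt and Hundrieser(2023)]{SH} T.~Staudt and S.~Hundrieser (2023). Convergence of empirical optimal transport in unbounded settings. arXiv preprint.

\bibitem[Talagrand(1992)]{Tal} M.~Talagrand (1992). The Ajtai--Koml\'os--Tusn\'ady matching theorem for general measures. In \emph{Probability in Banach Spaces, 8}. Birkh\"auser.

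\bibitem[Villani(2009)]{Vil} C.~Villani (2009). \emph{Optimal Transport: Old and New}. Springer.

\bibitem[Weed and Bach(2019)]{WB} J.~Weed and F.~Bach (2019). Sharp asymptotic and finite-sample rates of convergence of empirical measures in Wasserstein distance. \emph{Bernoulli} 25.

\bibitem[Wu and Yang(2016)]{WY} Y.~Wu and P.~Yang (2016). Minimax rates of entropy estimation on large alphabets via best polynomial approximation. \emph{IEEE Trans. Inform. Theory} 62.

\end{thebibliography}

\appendix
\section{Computation of the exponent}

\begin{lemma}\label{lem:exponent}
For $0<s\le d$, the exponent $D=\max\Theta$ satisfies \eqref{eq:Dbounds}. If $s$ is an integer, the maximum is attained at $m_l=2^{-\lceil l/s\rceil}$, and $D=\sum_lm_l$. If in addition $s$ divides $d$, the set $\mathcal M$ of maximizers is finite, and there is $\kappa>0$ such that $\Theta(m)\le D-\kappa\operatorname{dist}(m,\mathcal M)$ on $[0,1]^d$.
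\end{lemma}

\begin{proof}
If all $m_l$ equal $s/(s+d)$, the minimum that defines $\Theta(m)$ is attained at $v=m_1$ and at $v=1$. Its value is $sd/(s+d)$, which proves the lower bound in \eqref{eq:Dbounds}.

For arbitrary $m$, write $\Theta(m)=s(1-v_0)$ with $v_0\in[0,1]$. Then $G_m(v)\ge s(v-v_0)_+$ on $[0,1]$. Let $w\ge0$ be non-increasing on $(0,\infty)$, with $\int_a^{2a}w=1$ for all $a>0$. Writing $w$ as a mixture of indicators of initial intervals, we obtain
\begin{equation}\label{eq:weight}
 d\ge\int_0^1w\dif G_m\ge s\int_{v_0}^1w(v)\dif v .
\end{equation}
The choice $w(v)=1/(v\log2)$ gives $v_0\ge2^{-d/s}$, which is the upper bound in \eqref{eq:Dbounds}.

Let $s$ be an integer and write $d=qs+j$ with $0\le j<s$. The step function equal to $2^{i+1}$ on $(2^{-i-1},2^{-i}]$, $i\in\mathbb Z$, is also an admissible weight. For this weight, \eqref{eq:weight} gives $v_0\ge2^{-q}-(j/s)2^{-q-1}$, that is,
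\[
 \Theta(m)\le s(1-2^{-q})+j\,2^{-q-1}=\sum_{l=1}^d2^{-\lceil l/s\rceil}.
\]
For $m_l=2^{-\lceil l/s\rceil}$, almost every point lies in at most $s$ of the intervals $[m_l,2m_l]$. The function $s(1-v)+G_m(v)$ is then non-increasing, and $\Theta(m)=G_m(1)=\sum_lm_l$.

Finally, suppose that $s$ divides $d$ and that $m$ is a maximizer. Then $v_0=2^{-d/s}$, and \eqref{eq:weight} holds with equality for the strictly decreasing weight $1/(v\log2)$. This forces $0<m_l\le1/2$ for all $l$, and $G_m(v)=s(v-v_0)_+$ on $[0,1]$. Hence exactly $s$ of the intervals start at each of the points $v_0,2v_0,\dots,1/2$, and $m$ is determined up to the order of its entries.

The function $v\mapsto s(1-v)+G_m(v)$ is concave between consecutive points of $\{0,1,m_1,\dots,m_d\}$, so its minimum is attained in this set. Thus $\Theta$ is continuous, and it is affine on each simplex of some finite triangulation of $[0,1]^d$. Since $\mathcal M$ is finite, each simplex contains at most one maximizer, and this must be a vertex. The asserted linear decay holds on each simplex, and therefore on $[0,1]^d$.
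\end{proof}

\end{document}
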